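\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\smallskip\noindent\underline{#1}.}

\title[Bubble towers for wave maps]{Construction and classification of infinite time bubble towers for critical wave maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study forward-global $k$-corotational wave maps into the two-sphere. We prove that a solution with $J\ge2$ bubbles and no radiation exists if and only if $k\ge2$ and the signs of the bubbles alternate. Any well separated initial scales can be prescribed. Every such solution concentrates at universal rates: those of the Hwang--Kim examples if $k\ge3$, and iterated exponentials if $k=2$. We also classify signs and rates in the presence of radiation, under a mild condition on the data at spatial infinity. In particular, for $k=2$, all such data whose polar angle changes by at least $2\pi$ between the origin and infinity blow up in finite time. The main tool is a time-localized weighted estimate around multi-bubbles which needs no a priori decay rate.
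\end{abstract}

\maketitle

\section{Introduction}

We consider wave maps $\R^{1+2}\to\mathbb S^2$ with $k$-corotational symmetry, $k\ge1$. Their polar angle $u(t,r)$ solves
\begin{equation}\label{WM}
u_{tt}=\Delta u-\frac{k^2}{r^2}f(u),\qquad \Delta=\p_r^2+\frac1r\p_r,\qquad f(u)=\frac{\sin 2u}2 .
\end{equation}
All solutions below have finite energy
\[
E(u,u_t)=\pi\int_0^\infty\Big(u_t^2+u_r^2+k^2\frac{\sin^2u}{r^2}\Big)r\,dr
\]
and are normalized by $u(t,0)=0$. The energy is conserved and scale invariant. We write $\|g\|_H=\||g_r|+|g|/r\|_{L^2(rdr)}$. Up to symmetries, the only nonconstant static solution is the \emph{bubble} $Q(r)=2\arctan r^k$. For signs $\iota_j\in\{\pm1\}$ and scales $\la_j>0$, put $\cQ(\vec\la)=\sum_{j=1}^J\iota_jQ(\cdot/\la_j)$.

Let $u$ be defined for all $t\ge0$. The soliton resolution theorem of Jendrej and Lawrie \cite{JL3} (see \cite{DKMM} for $k=1$) provides $J\ge0$, signs, continuous scales, and a finite energy solution $u_L$ of $\p_t^2u_L=\Delta u_L-k^2r^{-2}u_L$ such that
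\begin{equation}\label{SR}
\|u-\cQ(\vec\la)-u_L\|_H+\|\p_t(u-u_L)\|_{L^2}+\frac{\la_1}t+\sum_{j=2}^J\frac{\la_j}{\la_{j-1}}\to0\qquad(t\to\infty).
\end{equation}
We call $u$ a \emph{pure $J$-bubble} if $u_L=0$. The question is which signs and scales occur in \eqref{SR}.

Pure two-bubbles were constructed by Jendrej \cite{J} and classified by Jendrej and Lawrie \cite{JL1,JL2}. Rodriguez \cite{Ro} showed that there are none for $k=1$. For $k\ge3$ and each $J$, Hwang and Kim \cite{HK} constructed a pure $J$-bubble with alternating signs and $\la_j\sim\gamma_jt^{-\alpha_j}$, where
\[
\alpha_j=\Big(\frac k{k-2}\Big)^{j-1}-1,\quad \gamma_1=1,\quad c_k\gamma_j^{k-2}=\alpha_j(\alpha_j+1)\gamma_{j-1}^k,\quad c_k=\frac{8k^2}{\|rQ'\|_{L^2}^2}.
\]
They left open the existence of such towers for $k=2$. In that case $c_2=16/\pi$.

\subsection{Main results}

Fix $Z\in C_c^\infty((1,2))$ with $\ip Z{rQ'}=1$, where $\ip\cdot\cdot$ is the inner product of $L^2(rdr)$. We normalize the scales by
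\begin{equation}\label{orth}
u=\cQ(\vec\la)+g,\qquad \ip{Z(\cdot/\la_j)}g=0\quad(1\le j\le J).
\end{equation}
This changes the scales in \eqref{SR} only by factors $1+o(1)$. Set
\[
d(t)=\|g\|_H+\|u_t\|_{L^2}+\max_{j\ge2}\la_j/\la_{j-1}.
\]

\begin{thm}[Towers with prescribed initial scales]\label{T1}
Let $k\ge2$, $J\ge2$ and $\iota_j=(-1)^{j-1}$. There are $\nu_0,C>0$ such that, for every $\vec\la^0\in(0,\infty)^J$ with $\nu:=\max_{j\ge2}\la^0_j/\la^0_{j-1}\le\nu_0$, there is a pure $J$-bubble on $[0,\infty)$ satisfying $\vec\la(0)=\vec\la^0$ and
\begin{equation}\label{decay}
d(t)\le C\Big(\frac{\nu}{1+t/\la_1^0}\Big)^{1/k}.
\end{equation}
\end{thm}

\begin{thm}[Classification of pure multi-bubbles]\label{T2}
Let $k\ge1$ and $J\ge2$. A pure $J$-bubble with signs $\iota_1,\dots,\iota_J$ exists if and only if $k\ge2$ and the signs alternate. For every such solution, $\la_1(t)$ has a limit in $(0,\infty)$. After rescaling this limit to $1$, the following hold.
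\begin{enumerate}
\item If $k\ge3$, then $\la_j(t)=(\gamma_j+o(1))t^{-\alpha_j}$ for all $j$.
\item If $k=2$, then for some $A>0$,
\[
\la_2(t)=(A+o(1))e^{-4t/\sqrt\pi},\qquad \log\la_j(t)=-(1+o(1))\frac{\la_{j-2}(t)}{\la_{j-1}(t)}\quad(3\le j\le J).
\]
\end{enumerate}
\end{thm}

Radiation of any size can be allowed if the incoming part of the data $(u_0,u_1)$ is regular near infinity, in the sense that
\begin{equation}\label{reg}
\lim_{R\to\infty}R\,\|\p_r(u_1+\p_ru_0)\|_{L^2(r>R)}=0 .
\end{equation}
For instance, this holds for all finite energy data equal to $(\ell\pi,0)$ for large $r$.

\begin{thm}[Classification with radiation]\label{T3}
Let $k\ge2$, let $u$ be a solution on $[0,\infty)$ whose data satisfy \eqref{reg}, and decompose it as in \eqref{SR}.
\begin{enumerate}
\item If $k=2$, the signs alternate, and for $2\le j\le J$ and any fixed large $t_0$,
\[
\log\la_j(t)=-\Big(\frac4{\sqrt\pi}+o(1)\Big)\int_{t_0}^t\frac{ds}{\la_{j-1}(s)}.
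\]
\item If $k\ge3$, there is $m\in\{0,\dots,J\}$ such that $\la_j=t^{1+o(1)}$ for $j\le m$, the signs $\iota_{m+1},\dots,\iota_J$ alternate, and $\la_{m+i}=t^{-\alpha_i+o(1)}$ for $1\le i\le J-m$. Moreover,
\[
c_kt^2\la_{m+i}^{k-2}\la_{m+i-1}^{-k}\to\alpha_i(\alpha_i+1)\qquad(2\le i\le J-m).
\]
\end{enumerate}
\end{thm}

Since $u_0(\infty)=\pi\sum_j\iota_j$ for a global solution, part (1) has the following consequence.

\begin{cor}[Blow-up for topological reasons]
Let $k=2$. Every finite energy solution whose data satisfy \eqref{reg} and $|u_0(\infty)-u_0(0)|\ge2\pi$ blows up in finite positive time.
\end{cor}

\begin{rem}[Non-uniqueness]
For $k\ge4$ the pure two-bubble is unique up to symmetries \cite{JL2}. This fails for all $J\ge3$ and $k\ge2$. Indeed, the scales attained by one solution and its rescalings form a set $\{a\vec\la(t)\}$ of measure zero in $\R^J$, while Theorem~\ref{T1} covers an open set. Hence there are uncountably many pure $J$-bubbles modulo symmetries.
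\end{rem}

\begin{rem}[What is not proved]
We do not show that $\vec\la^0$ determines the solution in Theorem~\ref{T1}, or that the cases $m\ge1$ of Theorem~\ref{T3} occur. We do not treat $k=1$ with radiation. Our solutions are constructed in the energy space, whereas those of \cite{HK} have one more derivative.
\end{rem}

\begin{rem}[Related works]
Finite time towers for $k=2$ were constructed in \cite{JK,KP}, and finite time blow-up with smooth radiation was excluded for $k\ge2$ in \cite{JYZ}. The construction of \cite{HK} has an analogue for Schr\"odinger maps \cite{Y}. For the harmonic map heat flow, multi-bubble dynamics are classified in \cite{KM} ($k\ge3$) and \cite{JeK} ($k=2$). The formulation of Theorems~\ref{T1} and \ref{T2}, and the idea of prescribing the initial parameters by a topological argument, follow the work of Jendrej and Lawrie on kink clusters \cite{JL4}.
\end{rem}

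\subsection{Notation}

Implicit constants depend only on $k,J,Z$ unless indicated. Spatial $L^2$ norms use $r\,dr$ unless $dr$ is written. We put
\[
\Lambda=r\p_r,\qquad \p_\pm=\p_r\pm\p_t,\qquad |g|_1=|g_r|+|g|/r,\qquad |\p g|=|g_t|+|g|_1 .
\]
Let $\psi=\Lambda Q=k\sin Q\simeq\min(r^k,r^{-k})$, and set
\[
Q_j=\iota_jQ(\cdot/\la_j),\qquad \psi_j=\psi(\cdot/\la_j),\qquad Z_j=Z(\cdot/\la_j),
\]
\[
x_j=\log\la_j,\qquad \rho_j=\la_j/\la_{j-1},\qquad p_j=\rho_j^k,\qquad \sigma_j=-\iota_{j-1}\iota_j,\qquad\rho=\max_j\rho_j .
\]
By convention $\rho_1=\rho_{J+1}=0$ and $\sigma_1=1$. For $k\ge2$ we also use
\[
\om_j=\sqrt{c_kp_j}/\la_j,\qquad \Om_j=|x_j'|+\om_j,\qquad e_j=\la_j\Om_j .
\]

\subsection{Strategy of proof and organization of paper}

Formally, $\la_j''=\sigma_j\om_j^2\la_j$. As explained in \cite{HK}, the energy norm of $g$ is too large to justify this for the inner bubbles, and one needs control at a higher regularity. For the classification, no such control is assumed.

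We obtain it as follows. To estimate $g$ in a backward light cone, it suffices to control the outgoing wave $\p_-(r^{1/2}u_t)$. If there is no radiation, this wave vanishes at null infinity, and integration along rays bounds it by the energy. This gains a derivative. Under \eqref{reg}, the same works with time reversed.

In Section~\ref{S3} we turn this into a weighted estimate. We use the conjugation of Rodnianski and Sterbenz \cite{RS} and an $r^p$-type multiplier in the spirit of Dafermos and Rodnianski \cite{DR}. The single-bubble estimates are combined through a triangular structure, an idea taken from the Morawetz functional of \cite{HK}.

In Section~\ref{S4} we justify the formal system, in Riccati form, with errors that are small at every time scale. No reference solution is used, so iterated exponentials cause no difficulty. Section~\ref{S5} proves Theorem~\ref{T3} and the rigidity part of Theorem~\ref{T2} for $k\ge2$. Section~\ref{S6} proves Theorem~\ref{T1}, which with $u\mapsto-u$ gives the existence part of Theorem~\ref{T2}. Section~\ref{S7} treats $k=1$.

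\section{Preliminaries}

\subsection{Known facts}
We use the following standard results.

\begin{enumerate}
\item[(F1)] Equation \eqref{WM} is locally well posed in the energy space, with continuous dependence on compact subintervals of the lifespan and persistence of smoothness. A solution extends beyond $T$ if, for some $R>0$, its energy in $\{r<R\}$ stays below a universal constant as $t\uparrow T$. See \cite{SS} and \cite[\S2]{JL3}.

\item[(F2)] Suppose solutions $u^n$ stay, on $[0,T]$, within a small universal distance of a compact set of multi-bubbles, and their data converge weakly. Then the solution with the limiting data exists on $[0,T]$ and is the weak limit of $u^n$ at each time. See \cite[Corollary A.6]{J} and \cite[Lemma C.2]{HK}.

\item[(F3)] A free wave satisfies $\|u_L(t)\|_{L^\infty}\to0$ and $\lim_{M\to\infty}\limsup_{t\to\infty}\|\p u_L(t)\|_{L^2(|r-t|>M)}=0$. See \cite{CKS}.

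\item[(F4)] There are $c,c'>0$ such that, under \eqref{orth} and as $d\to0$,
\begin{align*}
E(\cQ,0)&=JE(Q,0)-c'\textstyle\sum_j\sigma_jp_j+o(\sum_jp_j),\\
E(u,u_t)&\ge E(\cQ,0)+c(\|g\|_H^2+\|u_t\|_{L^2}^2)-o(\textstyle\sum_jp_j).
\end{align*}
See \cite[\S2]{JL3}.
\end{enumerate}
A pure $J$-bubble has energy $JE(Q,0)$. By (F4), for large $t$ it satisfies
\begin{equation}\label{energy}
\|g\|_H^2+\|u_t\|_{L^2}^2+\sum_jp_j\les\sum_{j:\,\sigma_j=1}p_j .
\end{equation}

\subsection{Decomposition}
The matrix $\la_j^{-2}\ip{Z_j}{\psi_i}$ has diagonal entries $1$ and off-diagonal entries $O(\min(\la_i/\la_j,\la_j/\la_i)^k)$. By the implicit function theorem, \eqref{orth} can therefore be imposed, in a locally unique way, whenever $u$ is close in $L^\infty$ to a multi-bubble with small $\rho$. The $x_j$ change by at most a constant times this distance. By (F3) this applies to \eqref{SR} for large $t$. In that case $g$ contains the radiation.

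We have $g_t=u_t+\sum_i\iota_ix_i'\psi_i$, and differentiation of \eqref{orth} gives
\[
\sum_i\iota_ix_i'\ip{Z_j}{\psi_i}-x_j'\ip{\Lambda Z_j}g=-\ip{Z_j}{u_t}.
\]
After division by $\la_j$, this is a system for $(\iota_i\la_i')$ whose matrix is close to a bounded triangular matrix with unit diagonal. Hence $\vec\la\in C^2$ and
\begin{equation}\label{speed}
|\la_j'|\les\|u_t\|_{L^2(r<2\la_1)}.
\end{equation}
Define $H_j=-\Delta+k^2r^{-2}f'(Q_j)$ and $N_j=f(\cQ+g)-\sum_if(Q_i)-f'(Q_j)g$. For each $j$,
\begin{equation}\label{geq}
u_{tt}=-H_jg-k^2r^{-2}N_j,\qquad g_{tt}=u_{tt}+\sum_i\iota_i\big(x_i''\psi_i-(x_i')^2\Lambda\psi_i\big).
\end{equation}
\emph{From here until the end of Section~\ref{S6}, we assume $k\ge2$.}

\subsection{Coercivity estimates}
Let $A_j=-\p_r+kr^{-1}\cos Q_j$. Then $A_j\psi_j=0$, $H_j=A_j^*A_j$, and
\[
A_jH_j=\widetilde H_jA_j,\qquad \widetilde H_j=-\Delta+r^{-2}(k^2+1+2k\cos Q_j).
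\]
We shall use the weights $\varpi_j=r^{-2}(r+\la_j)^{-1/2}$.

\begin{lem}\label{coer}
For $\varpi\in\{\varpi_j,r^2\varpi_j\}$,
\[
\int|h|_1^2\varpi\,rdr\les\int(A_jh)^2\varpi\,rdr+\la_j^{-4}\varpi(\la_j)\ip{Z_j}h^2 .
\]
\end{lem}
\begin{proof}
Scale $\la_j$ to $1$. Then $h=c\psi-\psi\int_1^r\psi^{-1}A_jh\,dr'$, with $|c|\les|\ip Zh|+\|A_jh\|_{L^2(1<r<2)}$. For $r'$ between $1$ and $r$,
\[
\frac{\varpi^{1/2}\psi(r)}{\varpi^{1/2}\psi(r')}\les\min(r/r',r'/r)^{k-1}.
\]
Schur's test on $L^2(dr/r)$ gives the bound for $h/r$. The bound for $h_r$ follows from the definition of $A_j$.
\end{proof}

\subsection{Estimates for multi-bubble interactions}
For $i<l$ we have
\begin{equation}\label{prod}
\psi_i\psi_l\les(\la_l/\la_i)^k\min(1,r/\la_l)^{2k},\qquad \ip{\psi_i}{\psi_l}\les\la_i^2(\la_l/\la_i)^k,\qquad\int\psi_i\psi_l\frac{dr}r\les\rho .
\end{equation}

\begin{lem}
If $\rho+\|g\|_{L^\infty}\le\eta\ll1$, then
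\begin{gather}
|N_j|_1\les r^{-1}\sum_{i<l}\psi_i\psi_l+\Big(\eta+\sum_{i\ne j}\psi_i\Big)|g|_1,\label{N1}\\
\iota_jk^2\int\psi_jN_j\frac{dr}r=8k^2\sigma_jp_j+O\Big(\eta p_j+p_{j+1}+\int\psi_jg^2\frac{dr}r\Big).\label{N2}
\end{gather}
\end{lem}
\begin{proof}
Write
\[
N_j=\Big[f(\cQ)-\sum_if(Q_i)\Big]+[f'(\cQ)-f'(Q_j)]g+[f(\cQ+g)-f(\cQ)-f'(\cQ)g].
\]
We use the identities
\begin{gather*}
f(a+b)-f(a)-f(b)=-2f(b)\sin^2a-2f(a)\sin^2b,\\
f'(a+b)-f'(a)=-2\sin b\sin(2a+b).
\end{gather*}
Together with $|\sin Q_i|\simeq|\Lambda Q_i|=\psi_i$ and Taylor's formula, they give \eqref{N1}.

For \eqref{N2}, note that $\psi_j\psi_i\les p_j+p_{j+1}$ when $i\ne j$. The third bracket is $O(g^2)$. The second term is $O(\eta\sum_{i\ne j}\psi_i\sum_l\psi_l)$, so it contributes $O(\eta(p_j+p_{j+1}))$. The first bracket equals
\[
-2k^{-2}\psi_j^2\sum_{i\ne j}f(Q_i)+O\Big(\sum_{a\ne j}\psi_a\sum_{b\ne c}\psi_b\psi_c\Big).
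\]
By \eqref{prod}, the error again contributes $O(\eta(p_j+p_{j+1}))$.

It remains to evaluate $-2\iota_j\int\psi_j^3f(Q_i)\,dr/r$. This is $O(p_{j+1})$ for $i>j$ and $O(\eta p_j)$ for $i<j-1$. For $i=j-1$, use $f(Q(r))=2r^k+O(r^{2k})$ and $\int\psi^3r^k\,dr/r=2k^2$. The result is $8k^2\sigma_jp_j+O(p_j^2)$.
\end{proof}

\section{Weighted estimate near multi-bubbles}\label{S3}

Put $U=r^{1/2}u_t$. In the sense of distributions,
\begin{equation}\label{transport}
\p_+\p_-U=r^{-2}\big(k^2\cos2u-\tfrac14\big)U .
\end{equation}
Equation \eqref{WM} also gives
\begin{equation}\label{Ug}
r^{-1/2}\p_-U=\p_r(u_t-g_r)+O\big(r^{-1}(|u_t|+|g|_1)+\rho r^{-2}\big).
\end{equation}

\begin{prop}[Weighted estimate]\label{key}
Let $\eta$ be small and $0<t_1\le1$. Let $u$ be a solution on $[0,t_1]$ satisfying \eqref{orth} and
\[
\rho+\sum_j|\la_j'|+\|g\|_{L^\infty}+\|\p g\|_{L^2(r<4+2\la_1)}\les\eta .
\]
Assume one of the following:
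\begin{enumerate}
\item $t_1=1$ and $\|r^2\p_-U(1)\|_{L^2((0,3),dr)}\les\eta$;
\item $g(t_1)=u_t(t_1)=0$.
\end{enumerate}
Then
\[
\int_0^{\min(t_1,1/2)}\Big\{\int_0^{1/4}|\p g|^2\varpi_J\,rdr+\sum_j\la_j^{3/2}(x_j'')^2\Big\}dt\les\eta^2+\sum_j\int_0^{t_1}e_j^4\la_j^{-5/2}dt .
\]
\end{prop}

\begin{proof}
\step{Step 0: Reduction and notation}
We may assume that $u$ comes from a smooth map. In case (2) this holds by (F1).

In case (1), \eqref{Ug} shows that $\phi=(u_t-g_r)(1)$ satisfies $\|r^2\phi_r\|_{L^2(r<3)}\les\eta$. By truncation and mollification, approximate $\phi$ in $L^2$ by $\phi^n\in C_c^\infty(0,\infty)$ with $\|r^2\phi^n_r\|_{L^2(r<2)}\les\eta$. Approximate $g(1)$ in $H$ by $g^n\in C_c^\infty(0,\infty)$ satisfying the same orthogonality conditions. The solutions with data $(\cQ+g^n,\phi^n+g^n_r)$ at time $1$ are smooth and converge to $u$ on $[0,1]$, and their scales converge in $C^1$. They satisfy the hypotheses with $(0,2)$ in place of $(0,3)$, which is all we use below. The conclusion passes to the limit by lower semicontinuity.

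Let $\chi=(1-t-r)_+^3$ and $\chi_0=(1-t)^3$. Then $\p_-\chi=0$ and $\chi\le\chi_0\les\chi+\min(r,1)^3$. By Young's inequality, for $\eps>0$ and $r/2\le r'\le r$,
\begin{equation}\label{cut}
r|\chi_r(t,r)|+|\chi(t,r)-\chi(t,r')|\le\eps\chi(t,r)+C_\eps r^3\mathbf 1_{r\le2}.
\end{equation}
Define
\[
\|h\|_j^2=\int_0^{t_1}\!\!\int h^2\varpi_j\,rdr\,dt,\qquad X_j=\|\chi\,\p g\|_j,\qquad X=\sum_jX_j,
\]
\[
a_j=\la_j^{3/4}|x_j''|,\qquad \mathsf s=\sum_je_j^2\la_j^{-5/4},\qquad B=\eta+\|\mathsf s\|_{L^2(0,t_1)}.
\]
Smoothness gives $|\p g|=O(r^{k-1})$ at the origin, so $X<\infty$. Note also that $\|r^3\mathbf 1_{r\le2}\p g\|_j\les\eta$. It suffices to prove $X+\sum_j\|\chi_0a_j\|_{L^2_t}\les B$.

\step{Step 1: Accelerations}
Let $G_j=\|\p g\|_{L^2(\la_j<r<2\la_j)}$. Differentiating \eqref{orth} twice gives
\[
\ip{Z_j}{g_{tt}}=2x_j'\ip{\Lambda Z_j}{g_t}+x_j''\ip{\Lambda Z_j}g-(x_j')^2\ip{\Lambda^2Z_j}g=O(G_j+\eta\la_j^2|x_j''|).
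\]
Insert \eqref{geq} and use \eqref{N1} to get
\[
\la_j^2|x_j''|\les G_j+e_j^2+p_{j+1}+\la_j^2\sum_{i\ne j}\min(\la_i/\la_j,\la_j/\la_i)^k\big(|x_i''|+(x_i')^2\big).
\]
Thus $a_j\les\la_j^{-5/4}G_j+\mathsf s+\eta\sum_ia_i$. The bound on $\chi_0$ and $G_j\les\eta$ give $\|\chi_0\la_j^{-5/4}G_j\|_{L^2_t}\les X_j+\eta$. Hence
\begin{equation}\label{acc}
\|\chi_0a_j\|_{L^2_t}\les X_j+\eta X+B .
\end{equation}

\step{Step 2: The outgoing derivative}
Integrating \eqref{transport} along an outgoing ray, with $s_1=t_1-t$, we find
\[
r^2|\p_-U(t,r)|\les(r+s_1)^2|\p_-U(t_1,r+s_1)|+\int_0^{s_1}|U(t+s,r+s)|\,ds .
\]
Therefore $\|r^2\p_-U(t)\|_{L^2((0,1),dr)}\les\eta$. In case (2), the term at time $t_1$ is bounded by \eqref{Ug}.

Fix $j$ and let $q=A_jg$. Then
\[
\p_-q=\p_r(u_t-g_r)+O\Big(r^{-1}|\p g|+r^{-1}\sum_i|x_i'|\psi_i\Big).
\]
Since $\|x_i'\psi_i\|_{L^2}\les\eta$, \eqref{Ug} yields
\begin{equation}\label{out}
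\|r^2\p_-q(t)\|_{L^2(r<1)}\les\eta\qquad(0\le t\le t_1).
\end{equation}

\step{Step 3: The multiplier}
Apply $A_j$ to \eqref{geq}. Since $\p_tA_j=x_j'\psi_j^2/r$ and $A_j\psi_j=0$, we obtain $q_{tt}+\widetilde H_jq=K$, where
\[
K=A_j\Big(-\frac{k^2}{r^2}N_j+\sum_{i\ne j}\iota_ix_i''\psi_i-\sum_i\iota_i(x_i')^2\Lambda\psi_i\Big)+2(\p_tA_j)g_t+(\p_t^2A_j)g .
\]
By \eqref{N1},
\begin{equation}\label{Kbound}
r^2|K|\les\eta\big(|\p g|+r|x_j''|\psi_j\big)+\sum_{i\ne j}\psi_i\big(|\p g|+r|x_i''|\big)+\sum_ir(x_i')^2\psi_i+\frac1r\sum_{i<l}\psi_i\psi_l .
\end{equation}
The function $v=r^{1/2}q$ solves
\[
-\p_+\p_-v+Vv=r^{1/2}K,\qquad r^2V=k^2+\tfrac34+2k\cos Q_j\ge\tfrac34 .
\]
Here $r^2V$ is decreasing in $r$. Let $\mathsf m=r^3\varpi_j=r(r+\la_j)^{-1/2}$. Because $|\la_j'|\les\eta$, the time derivatives of $\log\mathsf m$ and $\log V$ are $O(\eta/r)$. It follows that
\[
\p_+\mathsf m\gtrsim\mathsf m/r,\qquad-\p_-(\mathsf mV)\gtrsim\mathsf m/r^3 .
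\]
Multiply the equation by $2\chi^2\mathsf m\,\p_-v$ and integrate with respect to $dr\,dt$. The boundary term at $t=0$ is $\int\chi^2\mathsf m((\p_-v)^2+Vv^2)dr\ge0$. The terms at $r=0$ and $t=t_1$ vanish; in case (2) this is because $\vec\la'(t_1)=0$, so that $g_t(t_1)=0$. Hence
\[
\iint\chi^2\big\{(\p_+\mathsf m)(\p_-v)^2-\p_-(\mathsf mV)v^2\big\}\le\iint\big\{2\chi^2\mathsf m\,r^{1/2}K\p_-v+4\chi|\chi_r|\mathsf m(\p_-v)^2\big\}.
\]
We have $r^{1/2}\p_-v=r\p_-q+q/2$. Apply the Cauchy--Schwarz inequality, and estimate the last term by \eqref{cut} with a small fixed $\eps$ and by \eqref{out}. This gives
\begin{equation}\label{rp}
\|\chi q\|_j+\|\chi r\p_-q\|_j\les\|\chi r^2K\|_j+\eta .
\end{equation}

\step{Step 4: Recovering $g$}
Write $\bar\chi=\chi(t,\la_j(t))$. We have
\[
A_j(\chi g)=\chi q-\chi_rg,\qquad \ip{Z_j}{\chi g}=\ip{Z_j}{(\chi-\bar\chi)g}.
\]
Lemma~\ref{coer} with weight $\varpi_j$ and \eqref{cut} give $\|\chi|g|_1\|_j\les\|\chi q\|_j+\eps X_j+C_\eps\eta$.

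Next,
\[
rA_j(\chi\p_-g)=\chi r\p_-q-r\chi_r\p_-g+O(\chi|g|/r).
\]
Since $\ip{Z_j}{g_t}=x_j'\ip{\Lambda Z_j}g$, we also have
\[
|\ip{Z_j}{\chi\p_-g}|\les\int_{\la_j}^{2\la_j}\big(\chi|g|_1+|\chi-\bar\chi||\p g|\big)r\,dr .
\]
Lemma~\ref{coer} with weight $r^2\varpi_j$ then gives
\[
\|\chi\p_-g\|_j\les\|\chi r\p_-q\|_j+\|\chi|g|_1\|_j+\eps X_j+C_\eps\eta .
\]
Now use $g_t=g_r-\p_-g$, fix $\eps$ small, and apply \eqref{rp}. We obtain
\begin{equation}\label{Xj}
X_j\les\|\chi r^2K\|_j+\eta .
\end{equation}

\step{Step 5: Summation over the bubbles}
For all $i,j$,
\[
\varpi_j^{1/2}\les\theta_{ij}\Big(\frac r{\la_i}+\frac{\la_i}r\Big)^{1/4}\varpi_i^{1/2},\qquad\theta_{ij}=\min(1,\la_i/\la_j)^{1/4}.
\]
As $k\ge2$, this implies
\[
\|\chi\psi_i\,\p g\|_j\les\theta_{ij}X_i,\qquad \int r^2\psi_i^2\varpi_j\,rdr\les\theta_{ij}^2\la_i^{3/2}.
\]
For $i<l$, \eqref{prod} and $\varpi_j\le r^{-5/2}$ give $\int r^{-2}\psi_i^2\psi_l^2\varpi_j\,rdr\les p_l^2\la_l^{-5/2}$. Combining these bounds with \eqref{Kbound}, \eqref{Xj} and \eqref{acc}, we find
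\[
X_j\les\sum_{i<j}X_i+\eta^{1/4}X+B .
\]
Induction on $j$ gives $X\les\eta^{1/4}X+B$, so $X\les B$. The bound on $a_j$ follows from \eqref{acc}.
\end{proof}

\section{Modulation estimates}\label{S4}

We treat three situations together.
\begin{enumerate}
\item[(P)] $u$ is a pure $J$-bubble.
\item[(R)] $u$ is as in Theorem~\ref{T3}, with $J\ge1$.
\item[(B)] $u$ is defined on $[0,T]$, $d$ is small there, and $(u,u_t)(T)=(\cQ(\vec\mu),0)$ for some $\vec\mu$. We extend $u$ to a solution on $[0,2T]$ by $u(2T-t)=u(t)$.
\end{enumerate}
In cases (P) and (R), the statements of this section hold for any given small $\eta>0$ once $t$ is large. In case (P) one may take $\eta=C\sup_{s\ge t/2}d(s)$. In case (B) one may take any small $\eta\ge C\sup d$.

\subsection{Verification of the hypotheses}
In all three cases,
\begin{equation}\label{small}
\rho+\sum_j|\la_j'|+\|g\|_{L^\infty}+\|\p g\|_{L^2(r<t/2+2\la_1)}+t\int_{t/2}^\infty|\p g|\frac{dr}r\le\eta .
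\end{equation}
For (P) and (B), this follows from \eqref{speed} and the Cauchy--Schwarz inequality. For (R) we use \eqref{SR} and (F3) as well; the strip $|r-t|\le M$ contributes $O_u((M/t)^{1/2})$ to the last term.

\begin{lem}[Gain of a derivative]\label{gain}
In case (P), and in case (B) for $t\le T$,
\[
\|\p_-U(t)\|_{L^2((a,2a),dr)}\les\eta/a\qquad(a>0).
\]
In case (R), the same bound holds for $\p_+U(t)$ when $0<a\le t/8$.
\end{lem}
\begin{proof}
By \eqref{transport}, the difference $\p_-U(t,\cdot)-\p_-U(t+s,\cdot+s)$ is bounded in $L^2((a,2a),dr)$ by
\[
C\int_0^s(a+s')^{-2}\|u_t(t+s')\|_{L^2}\,ds'\les\eta/a .
\]
In case (B), take $s=T-t$ and use $|\p_-U(T)|\les\eta r^{-3/2}$, which follows from \eqref{Ug}. In case (P), write
\[
\p_-U=\p_r\big(r^{1/2}(u_t-u_r)\big)+O\big(r^{-1/2}(|u_r|+|\sin u|/r)\big).
\]
By \eqref{SR}, the energy of $u(t+s)$ in $\{r>s\}$ tends to zero as $s\to\infty$. So $\p_-U(t+s,\cdot+s)\to0$ in distributions, and the claim follows.

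In case (R) we integrate along incoming rays:
\[
|\p_+U(t,r)|\les|\p_+U(0,r+t)|+\int_0^t(r+s)^{-2}|U(t-s,r+s)|\,ds .
\]
The first term has norm $o(1/t)$, by \eqref{reg} and finiteness of the energy. By \eqref{SR} and (F3), there is $M$ such that $\|u_t(t')\|_{L^2(|r-t'|>M)}\le\eta$ for all $t'\ge0$. The part of $U$ outside this strip contributes $O(\eta/a)$, as above. Each ray meets the strip for a time at most $M$, at radius at least $t/4$. By Cauchy--Schwarz, the part inside contributes $O_u(t^{-2}(Mt)^{1/2})=o(1/t)$.
\end{proof}

\subsection{The reduced system}
For $L>0$, define the scale invariant average
\[
[h]_{t,L}=\Big(L^{3/2}\int_{t-L}^{t+L}|h(s)|^{5/2}ds\Big)^{2/5}.
\]
Let
\[
y_j=-\frac{\iota_j\ip{\psi_j}{u_t}}{\|\psi_j\|_{L^2}^2},\qquad \Theta=\int_0^\infty\frac{|\p g|}{r+\la_J}\,dr,\qquad S_j=e_j^{1/k}\Om_j,\qquad S=\sum_jS_j,\qquad \cR=\Theta+S .
\]
Up to normalization, $y_j$ is the refined modulation parameter of \cite{HK}. By \eqref{small}, $e_j\les\eta$.

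\begin{prop}[Modulation estimates]\label{mod}
We have
\begin{align}
|y_j-x_j'|&\les\cR+\eta\om_j,\label{m1}\\
|y_j'+y_j^2-\sigma_j\om_j^2|&\les\cR^2+\cR\Om_j+\eta\Om_j^2.\label{m2}
\end{align}
For $0<L\le t/100$, with $t\le3T/2$ in case (B), we also have
\begin{equation}\label{m3}
[\cR]_{t,L}\les\eta+[S]_{t,3L},\qquad L^{3/2}\int_{t-L}^{t+L}\la_j^{3/2}(x_j'')^2ds\les1+[S]_{t,3L}^{5/2}.
\end{equation}
\end{prop}
\begin{proof}
\step{Proof of \eqref{m1}}
Let $D_j=\la_j^{-2}\ip{\psi_j}{|u_t+\iota_jx_j'\psi_j|}$, so that $|y_j-x_j'|\les D_j$. Since $\la_j^{-2}r\psi_j\les(r+\la_J)^{-1}$, \eqref{prod} gives
\[
D_j\les\Theta+\sum_{i>j}p_i\Om_i+\sum_{i<j}\frac{\eta}{\la_i}\Big(\frac{\la_j}{\la_i}\Big)^{k-2}\les\cR+\eta\om_j .
\]
Here we used $p_i\les e_i^2$ and $\om_j\simeq\rho_j^{k/2-1}/\la_{j-1}$.

\step{Proof of \eqref{m2}}
Differentiate $\la_jy_j$. Using \eqref{geq}, $H_j\psi_j=0$ and $\ip{\Lambda\psi+\psi}\psi=0$, we obtain
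\[
y_j'+x_j'y_j=\frac{\iota_jk^2}{\|\psi\|_{L^2}^2\la_j^2}\int\psi_jN_j\frac{dr}r+O(|x_j'|D_j).
\]
Apply \eqref{N2}. Its main term gives $\sigma_j\om_j^2$, and $p_{j+1}/\la_j^2\simeq\rho_{j+1}^2\om_{j+1}^2\les S^2$. Also $|g(r)|\le\int_0^r|g_r|\,dr'\le(r+\la_J)\Theta$. Hence
\[
\la_j^{-2}\int\psi_jg^2\frac{dr}r\les\int\frac{g^2}{(r+\la_J)^2}\frac{dr}r\le\Theta^2 .
\]
Finally, replace $x_j'y_j$ by $y_j^2$ using \eqref{m1}.

\step{Proof of \eqref{m3}}
In case (P), rescale $[t-L,t+3L]$ to $[0,1]$. Proposition~\ref{key} applies, by \eqref{small} and a dyadic summation of Lemma~\ref{gain}. In case (R), do the same on $[t-3L,t+L]$ with time reversed. In case (B), treat the part of $[t-L,t+L]$ before $T$ as in case (P), using alternative (2) of the proposition if $t+3L>T$. The part after $T$ is handled by reflection.

Since $e_j^4\la_j^{-5/2}=(e_j^{3/5}\Om_j)^{5/2}\les S^{5/2}$, the second estimate follows at once. For the first, work in the rescaled variables and let $n(t)^2=\int_0^{1/4}|\p g|^2\varpi_J\,rdr$. By \eqref{small}, the region $r>1/4$ contributes $O(\eta)$ to $\Theta$. Summing over dyadic $R\le1/4$, we get
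\[
\Theta\les\eta+\sum_R\frac{\min\{\eta,\;nR(R+\la_J)^{1/4}\}}{R+\la_J}\les\eta+\eta^{1/5}n^{4/5}.
\]
Indeed, the summand is $O(\min(\eta/R,nR^{1/4}))$ for $R\ge\la_J$, and $O(\eta^{1/5}n^{4/5}(R/\la_J)^{4/5})$ for $R<\la_J$. Thus $\Theta^{5/2}\les\eta^{5/2}+\eta^{1/2}n^2$, and Proposition~\ref{key} finishes the proof.
\end{proof}

The next lemma shows that a bound on the $\om_j$ controls everything else. Write $S_{>n}=\sum_{j>n}S_j$, so that $S_{>J}=0$.

\begin{lem}[Local control]\label{local}
Let $1\le n\le J$ and $0<L\le t/200$, with $t\le4T/3$ in case (B). Assume that $L\om_j\le1$ on $[t-2L,t+2L]$ for all $j\le n$, and that
\[
\eps:=\eta^{1/k}+[S_{>n}]_{t,2L}\le1 .
\]
Then for $j\le n$, on $I=[t-L,t+L]$,
\begin{gather}
L|y_j|+[\Om_j]_{t,L}\les1,\qquad e_j\les(\la_j/L)^{1/4},\label{l1}\\
\int_I|y_j-x_j'|+L\int_I|y_j'+y_j^2-\sigma_j\om_j^2|\les\eps .\label{l2}
\end{gather}
\end{lem}
\begin{proof}
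By \eqref{m1}, $\Om_j\les|y_j|+\om_j+\cR$. So \eqref{m2} gives $y_j'+\frac12y_j^2\le C(\om_j+\cR)^2$. Let $\phi$ be a cutoff equal to $1$ on $[s-\ell,s+\ell]$ and supported in $[s-2\ell,s+2\ell]$. Multiply by $|y_j|^{1/2}\phi^{5/2}$, integrate by parts, and use Young's inequality. This gives
\[
[y_j]_{s,\ell}\les1+[\om_j+\cR]_{s,2\ell}.
\]
Let $\Gamma$ be the supremum of $\sum_{j\le n}[\Om_j]_{s,\ell}$ over all $(s,\ell)$ with $[s-12\ell,s+12\ell]\subset[t-2L,t+2L]$. It is finite because the $\Om_j$ are continuous. For such $(s,\ell)$, \eqref{m3} and $S_j\les\eta^{1/k}\Om_j$ give
\[
\sum_{j\le n}[\Om_j]_{s,\ell}\les1+\eta^{1/k}\sum_{j\le n}[\Om_j]_{s,6\ell}\les1+\eta^{1/k}\Gamma .
\]
In the last step we split $[s-6\ell,s+6\ell]$ into twelve equal intervals, each of which is allowed in the supremum. Hence $\Gamma\les1$.

Cover $I$ by boundedly many intervals of length $L/100$. Using \eqref{m3} again, we get
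\[
[\Om_j]_{t,L}\les1,\qquad[\cR]_{t,L}\les\eps,\qquad\int_I\la_j^{3/2}(x_j'')^2\les L^{-3/2}.
\]
Now \eqref{l2} follows from \eqref{m1}, \eqref{m2} and H\"older's inequality. Both the mean and the total variation of $y_j$ on $I$ are $O(1/L)$, so $L|y_j|\les1$. Finally, $\la_j$ varies by a bounded factor on $I$, and
\[
\sup_I|x_j'|\les L^{-1}+\int_I|x_j''|\les L^{-1}+L^{-1/4}\la_j^{-3/4}.
\]
Together with $e_j\les1$, this gives the bound on $e_j$.
\end{proof}

\section{Proof of the classification for $k\ge2$}\label{S5}

\subsection{The case $k\ge3$}
Put $a=k/2-1>0$. For $j\ge2$,
\begin{equation}\label{logom}
(\log\om_j)'=ax_j'-\tfrac k2x_{j-1}' .
\end{equation}

\begin{lem}[Universal bound]\label{univ}
There is $M=M(k,J,Z)$ such that, if $\eta$ is small enough, then $t\om_j(t)\le M$ for all $j$. This holds for large $t$ in cases (P) and (R), and for $0<t\le T$ in case (B).
\end{lem}
\begin{proof}
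We use a doubling argument, as in \cite{PQS}. Let $\om=\max_j\om_j$. If the claim fails, there are solutions with $\eta_n\to0$ and times $t_n$ with $t_n\om(t_n)\to\infty$. Let $s_n$ maximize $(t_n/4-|s-t_n|)\om(s)$, and let $\ell_n=\frac12(t_n/4-|s_n-t_n|)$. Then $\om\le2\om(s_n)$ on $[s_n-\ell_n,s_n+\ell_n]$, and $\ell_n\om(s_n)\to\infty$.

Translate $s_n$ to $0$ and rescale so that $\om(s_n)=1$. Apply Lemma~\ref{local} to all $J$ bubbles, and use \eqref{logom}. A subsequence of $(y_j,\om_j)_j$ converges locally uniformly to a bounded solution on $\R$ of
\[
y_j'=\sigma_j\om_j^2-y_j^2,\qquad\om_j'=\om_j\big(ay_j-\tfrac k2y_{j-1}\big)\ \ (j\ge2),\qquad\om_1=0,
\]
with $\max_j\om_j(0)=1$.

Take the first $j$ with $\om_j\not\equiv0$; then $\om_j>0$ everywhere. Since $y_{j-1}'=-y_{j-1}^2$ on $\R$, we have $y_{j-1}=0$. Hence $Y=\om_j^{1/a}$ solves $Y''=\sigma_jY^{k-1}$. A bounded function on $\R$ cannot be strictly convex or strictly concave, so this is a contradiction.
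\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}(2) and of rigidity in Theorem~\ref{T2} for $k\ge3$]
We are in case (P) or (R). Let $\tau=\log t$, $z_j=ty_j$ and $w_j=t\om_j$, and let a dot denote $d/d\tau$. By Lemma~\ref{univ}, Lemma~\ref{local} applies with $n=J$, $L\simeq t$ and $\eps\to0$.

Consequently $(z_j,w_j)_j$ is bounded, and $\int_\tau^{\tau+1}|\dot x_j-z_j|\to0$. Any sequence of translates by times tending to infinity has a subsequence converging locally uniformly to a bounded solution on $\R$ of
\[
\dot z_j=z_j-z_j^2+\sigma_jw_j^2,\qquad\dot w_j=w_j\big(1+az_j-\tfrac k2z_{j-1}\big)\ \ (j\ge2),\qquad w_1=0 .
\]
We call these solutions \emph{limit orbits}.

\step{Step 1: If $w_j\to0$, then $z_j\to0$ or $z_j\to1$}
On a limit orbit, $z_j$ is identically $0$, is identically $1$, or increases from $0$ to $1$. If $z_j\not\to0$, then $z_j(\tau)\ge\frac12$ for arbitrarily large $\tau$. By compactness, for large $\tau$ the inequality $z_j(\tau)\ge\frac12$ implies $z_j(\tau+1)\ge\frac12$. So on every limit orbit $z_j\ge\frac12$ along a sequence tending to $-\infty$. This forces $z_j\equiv1$.

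\step{Step 2: If $z_{j-1}\to1$, then $w_j\to0$}
Suppose $w_j>0$ on a limit orbit. Then $Y=w_j^{1/a}$ satisfies
\[
\dot Y=(z_j-1)Y,\qquad\ddot Y+\dot Y=\sigma_jY^{k-1}.
\]
Since $Y$ and $\dot Y$ are bounded, $\int_\R Y^{k-1}<\infty$. Hence $Y$ and $\dot Y$ tend to zero at $\pm\infty$. Integrating the equation gives $\int_\R Y^{k-1}=0$, a contradiction.

\step{Step 3: The case $z_{j-1}\to-\alpha_i$}
Let $\beta=\alpha_{i+1}=(2+k\alpha_i)/(k-2)$. We claim that
\[
\sigma_j=1,\qquad w_j^2\to\beta(\beta+1),\qquad z_j\to-\beta .
\]
First we show $\liminf w_j>0$. Otherwise there are $\tau_n\to\infty$ with $w_j(\tau_n)\to0$ and $w_j(\tau_n)\le w_j(\tau_n-1)$. The corresponding limit orbit has $w_j\equiv0$, and so $z_j\ge0$. By \eqref{logom},
\[
\log w_j(\tau_n)-\log w_j(\tau_n-1)\ge a\beta-o(1)>0,
\]
a contradiction.

On every limit orbit, $Y=w_j^{1/a}>0$ then satisfies
\[
\dot Y=(z_j+\beta)Y,\qquad\ddot Y=(2\beta+1)\dot Y+\big(\sigma_jw_j^2-\beta(\beta+1)\big)Y .
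\]
On some limit orbit, $w_j$ has a global minimum equal to $\liminf w_j$. At this point $\sigma_jw_j^2\ge\beta(\beta+1)$. Hence $\sigma_j=1$ and $\liminf w_j^2\ge\beta(\beta+1)$. The same argument at a maximum gives $\limsup w_j^2\le\beta(\beta+1)$. So $Y$ is constant and $z_j=-\beta$ on every limit orbit, which proves the claim.

\step{Step 4: Conclusion}
Start from $w_1=0$ and apply Steps 1 and 2 alternately. We find $m$ such that $z_j\to1$ for $j\le m$ and, if $m<J$, $z_{m+1}\to0=-\alpha_1$. Step 3 then applies to $j=m+2,\dots,J$ in turn. This gives the conclusions of Theorem~\ref{T3}(2) in both cases (P) and (R).

In case (P), \eqref{speed}, \eqref{energy} and Lemma~\ref{univ} give
\[
t|x_1'|\les\max_{j\ge2}\frac{t\la_j\om_j}{\la_1}\les\rho_2\to0 .
\]
Thus $m=0$, and so $\rho_2=t^{-\alpha_2+o(1)}$. It follows that $x_1'$ is integrable and $\la_1$ has a positive limit. The limits of the $w_j$ now give $\la_j\sim\gamma_jt^{-\alpha_j}$ by induction on $j$.
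\end{proof}

\subsection{The case $k=2$}
Now $\om_j=4/(\sqrt\pi\la_{j-1})$ for $j\ge2$. Therefore
\begin{equation}\label{slow}
\om_{j-1}\le\om_j,\qquad|(\log\om_j)'|=|x_{j-1}'|\les\eta\om_j .
\end{equation}
Each bubble has its own time scale, and we argue from the inside out. If Lemma~\ref{local} applies with $L\simeq1/\om_n(t)$, then \eqref{l1} gives $e_n\les\rho_n^{1/4}$, and hence
\begin{equation}\label{inner}
\int_{t-L}^{t+L}s^{3/2}S_n^{5/2}ds\les\rho_n(t)^{5/16}\big(t\om_n(t)\big)^{3/2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T3}(1) and of rigidity in Theorem~\ref{T2} for $k=2$]
For $n\ge2$ let $\tau_n=\int_{t_0}^t\om_n$. Since $\la_{n-1}=o(t)$, we have $t\om_n\to\infty$ and $\tau_n\to\infty$. By \eqref{slow}, $t\om_n=e^{o(\tau_n)}$. We prove, for $n=J,\dots,2$ in turn, that
\begin{equation}\label{ind}
\sigma_n=1,\qquad y_n/\om_n\to-1,\qquad\int_t^\infty s^{3/2}S_n^{5/2}ds\les_ue^{-\tau_n(t)/4}.
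\end{equation}

Assume this for all larger indices. Then Lemma~\ref{local} applies with $L=1/(2\om_n(t))$ and $\eps\to0$. In the variable $\tau=\tau_n$, the function $z=y_n/\om_n$ is bounded, and
\begin{equation}\label{ric}
\int_\tau^{\tau+1}\big(|\dot z-\sigma_n+z^2|+|\dot x_n-z|+|\dot x_{n-1}|\big)\les\eps .
\end{equation}
Here $\eps$ stands for its supremum over the interval. Limit orbits are thus bounded solutions of $\dot z=\sigma_n-z^2$ on $\R$, which forces $\sigma_n=1$. As in Step 1 above, $z\to-1$ or $z\to1$. The second option contradicts $\rho_n\to0$. Hence
\[
\log\rho_n=-(1+o(1))\tau_n,\qquad\log\la_n=-(1+o(1))\tau_n .
\]
Summing \eqref{inner} over unit intervals in $\tau_n$ completes the proof of \eqref{ind}. This also proves Theorem~\ref{T3}(1).

For $j\ge3$ we have $d\tau_j=\rho_{j-1}^{-1}d\tau_{j-1}$. By \eqref{ric} and \eqref{ind}, over an interval of length $h$ in $\tau_{j-1}$ the quantity $\log\rho_{j-1}^{-1}$ increases by $h+o(1+h)$. Therefore $\tau_j=(1+o(1))\rho_{j-1}^{-1}$. This is the formula for $\log\la_j$ in Theorem~\ref{T2}.

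Finally, consider case (P). By \eqref{speed} and \eqref{energy},
\[
|dx_1/d\tau_2|\les d(t)\les\rho\les_ue^{-\tau_2/2}.
\]
So $\la_1$ has a positive limit, which we normalize to $1$. Then $\tau_2\simeq t$, and both $d(t)$ and $\la_1-1$ decay exponentially. By \eqref{ind} and the choice of $\eta$ in case (P), so does $\eps$ in \eqref{ric} for $n=2$.

The function $\phi=z+1$ tends to zero and solves $\dot\phi=(2-\phi)\phi+h$, where $\int_\tau^\infty|h|$ decays exponentially. It follows that $|\phi(\tau)|\le\int_\tau^\infty|h|$ for large $\tau$. By \eqref{ric}, $x_2+\tau_2$ converges. So does $\tau_2-4t/\sqrt\pi$, and this gives the formula for $\la_2$.
\end{proof}

\section{Proof of the construction}\label{S6}

In this section $\sigma_j=1$ for all $j$. Fix a small $\eta$, and then $\eta_1>0$ such that Section~\ref{S4} applies in case (B) whenever $d\le\eta_1$.

\begin{prop}[A priori bounds]\label{apriori}
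Let $u$ be as in (B), with $d\le\eta_1$ on $[0,T]$ and $\vec\la(0)=\vec\la^0$. If $\nu$ is small enough, depending on $\eta$, then \eqref{decay} holds on $[0,T]$ with $C=C(\eta)$. Moreover $|x_j(t)|\le F(t)$, where $F$ is a locally bounded function on $[0,\infty)$ that depends on $\vec\la^0$ but not on $T$ or $u$.
\end{prop}

\begin{proof}
We treat $n=J,\dots,1$ in turn. When $k=2$, we assume inductively that
\begin{equation}\label{indB}
\int_{[\la_{i-1}^0/2,\,T]}t^{3/2}S_i^{5/2}dt\les_\eta\nu^{1/5}\qquad(i>n).
\end{equation}
For $t\le\la_n^0$ we have $\la_n(t)\simeq\la_n^0$, because $|\la_n'|\le\eta$.

\step{Step 1: A barrier for $y_n$}
Let $t\in[\la_n^0,T]$. If $k\ge3$, set $W=1/t$ and $\theta=0$. If $k=2$, set
\[
W=\frac1t+\om_n,\qquad\theta(t)=\min\Big\{\frac12,\ \frac1{32}\int_t^TW\Big\}.
\]
In both cases $|W'|\les W^2$. Lemma~\ref{local} applies to the $n$-th bubble with $L\simeq1/W(t)$ and $\eps\les\eta^{1/k}$. For $k\ge3$ this follows from Lemma~\ref{univ}, applying Lemma~\ref{local} to all $J$ bubbles. For $k=2$ it follows from \eqref{slow} and \eqref{indB}. Times beyond $T$ are covered by reflection.

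Let $b=\frac1{4t}-\theta\om_n$. Using \eqref{slow} and $|\theta'|\le W/32$ when $k=2$, we compute
\[
b'+b^2-\om_n^2\le-\frac3{16t^2}-\Big(\frac34-C\eta\Big)\om_n^2+\frac{W^2}{32}\le-\frac{W^2}{16}.
\]
Also $|y_n|+|b|\les W$. In the variable $\tau=\int W\,dt$, the function $\Phi=(y_n-b)/W$ therefore satisfies
\[
\dot\Phi\ge\tfrac1{16}-C|\Phi|-|h|,\qquad\int_{I}|h|\,d\tau\le C_0\eta^{1/k}(1+|I|)
\]
for every $\tau$-interval $I$. Since $y_n(T)=0$, we have $\Phi<0$ at $t=T$.

We claim that $\Phi\le2C_0\eta^{1/k}$. Otherwise there is an interval $I$ on which $\Phi$ passes from $2C_0\eta^{1/k}$ to $0$ while staying between these values. For small $\eta$, the differential inequality shows that the increment of $\Phi$ over $I$ is at least $-C_0\eta^{1/k}$. This is a contradiction.

Thus $y_n\le b+C\eta^{1/k}W$. Integrate and use \eqref{l2}. For $k=2$, note that $\theta=\frac12$ outside a $\tau$-interval of length $16$. We obtain
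\begin{equation}\label{upper}
\la_n(t)\les\la_n^0\Big(\frac t{\la_n^0}\Big)^{1/3}\exp\Big(-\frac{\mathbf 1_{k=2}}3\int_{\la_n^0}^t\om_n\Big).
\end{equation}
From \eqref{l1} we also have
\begin{equation}\label{lower}
|x_n(t)-x_n(0)|\les1+\int_{\la_n^0}^tW .
\end{equation}

\step{Step 2: Decay of the ratio}
For $n\ge2$ we claim that
\begin{equation}\label{ratio}
p_n(t)^{1/2}\les_\eta\Big(\frac\nu{1+t/\la_{n-1}^0}\Big)^{2/3}.
\end{equation}
Let $t_*=\la_{n-1}^0/2$. For $t\le t_*$ we have $\la_{n-1}\simeq t_*$, and \eqref{upper} gives $\rho_n\les\nu^{2/3}$. For $t\ge t_*$ and $k\ge3$, Lemma~\ref{univ} and \eqref{upper} give
\[
p_n^{1/2}\les\la_n/t\les(\la_n^0/t)^{2/3}.
\]

For $t\ge t_*$ and $k=2$, let $\tau_*=\int_{t_*}^t\om_n$. From $\la_{n-1}\le2t_*+\eta t$ we get $W\simeq\om_n$ and $t/t_*\les\eta^{-1}e^{C\eta\tau_*}$. From \eqref{slow} we get $\la_{n-1}\gtrsim t_*e^{-C\eta\tau_*}$. Together with \eqref{upper}, these bounds give
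\[
\rho_n\les_\eta\nu^{2/3}e^{-\tau_*/4},\qquad t/t_*+t\om_n\les_\eta e^{C\eta\tau_*}.
\]
This proves \eqref{ratio}. Summing \eqref{inner} over unit intervals in $\tau_*$ proves \eqref{indB} for $i=n$, which closes the induction.

\step{Step 3: Conclusion}
By (F4) and conservation of energy,
\[
\|g(t)\|_H^2+\|u_t(t)\|_{L^2}^2\les\sum_j\big(p_j(t)+p_j(T)\big).
\]
So \eqref{ratio} implies \eqref{decay}. Finally, apply \eqref{lower} for $n=1,\dots,J$ in this order. As $W$ depends only on $t$ and $\la_{n-1}$, this produces the function $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Let $\mathcal U$ be the set of $(T,\vec\mu)\in[0,\infty)\times(0,\infty)^J$ such that the solution with data $(\cQ(\vec\mu),0)$ at time $T$ exists on $[0,T]$ and satisfies $d<\eta_1$ there. By (F1), $\mathcal U$ is relatively open and the map $\Psi(T,\vec\mu)=\vec\la(0)$ is continuous on it. Clearly $\Psi(0,\vec\mu)=\vec\mu$.

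Take $\nu_0$ so small that \eqref{decay} gives $d\le\eta_1/2$. We claim that, for each $T_1$, the set
\[
\{(T,\vec\mu)\in\mathcal U:\ T\le T_1,\ \Psi(T,\vec\mu)=\vec\la^0\}
\]
is compact. By Proposition~\ref{apriori}, the corresponding solutions have $d\le\eta_1/2$ and scales in a fixed compact subset of $(0,\infty)^J$. So any sequence in the set has a limit point $(T,\vec\mu)$. The solution associated with $(T,\vec\mu)$ obeys the same bounds as long as it exists. Its energy therefore does not concentrate at the origin, and by (F1) it exists on $[0,T]$. This proves the claim.

By homotopy invariance, the Brouwer degree of $\Psi(T,\cdot)$ at $\vec\la^0$ equals $1$ for every $T$. Hence for each $T$ there is a solution $u^T$ on $[0,T]$ with initial scales $\vec\la^0$ that satisfies the bounds of Proposition~\ref{apriori}.

Along a sequence $T\to\infty$, the data of $u^T$ at time $0$ converge weakly. By \eqref{speed} and the bound $|x_j|\le F$, we may also assume that the scales converge locally uniformly to positive functions. By (F2), the limiting data give a solution $u$ on $[0,\infty)$ which is the weak limit of $u^T$ at each time. The conditions \eqref{orth} pass to the limit, and so does \eqref{decay}, by lower semicontinuity. By \eqref{speed}, $\la_1=o(t)$. Thus $u$ is a pure $J$-bubble with $\vec\la(0)=\vec\la^0$.
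\end{proof}

\section{Nonexistence for $k=1$}\label{S7}

We complete the proof of Theorem~\ref{T2} by an ejection argument in the spirit of \cite{Ro,JL3}. Suppose that $u$ is a pure $J$-bubble with $k=1$ and $J\ge2$.

Let $\delta^2$ be the left side of \eqref{energy}. Let $n$ be the largest index with $\sigma_n=1$ and $\limsup p_n/\delta^2>0$; it exists by \eqref{energy}, and $n\ge2$. Put $P=\sum_{j<n}p_j$. Then $\delta^2\les p_n+P$ for large $t$. Moreover, there is $c_0>0$ such that $p_n\ge c_0P$ at arbitrarily large times. We call such times \emph{good}. Constants in this section may depend on $c_0$.

\begin{lem}\label{eject}
Let $t$ be a large good time. There are nearest times $t_-<t<t_+$ at which $\la_n(t_\pm)/\la_n(t)\in\{\frac12,2\}$, and at least one of these two ratios equals $2$. Furthermore,
\[
|t_\pm-t|\les\la_{n-1}(t)\,p_n(t)^{1/3}.
\]
\end{lem}

\begin{proof}
It suffices to prove this along a subsequence of any sequence of good times $t\to\infty$. Put
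\[
\la=\la_n(t),\qquad p=p_n(t),\qquad R=\la/\sqrt p=\la_{n-1}(t)\sqrt p,\qquad\ell=\log(1/p).
\]
Let $I$ be the maximal interval around $t$, inside $[t-R\ell,t+R\ell]$, on which $\la/2\le\la_n\le2\la$. Since $R\ell=o(\la_{n-1}(t))$, \eqref{speed} shows that the scales $\la_j$ with $j<n$ vary by factors $1+o(1)$ on $I$. Hence $\delta^2\simeq p$ on $I$.

Fix a small $\eps>0$ and a smooth compactly supported $\chi\ge0$ with $\chi=1$ on $[0,1]$ and $|r\chi'|+|r^2\chi''|\le\eps$. Let $\phi=r^2\chi(r/R)$ and
\[
\zeta=\frac12\int\phi\Big(u_t^2+u_r^2+\frac{\sin^2u}{r^2}\Big)r\,dr .
\]
The local conservation laws for energy and momentum give
\[
\zeta'=-\int\phi_ru_tu_r\,rdr,\qquad\zeta''=\frac12\int\Delta\phi\,u_t^2\,rdr+\frac12\int\Big(\frac{\phi_r}r\Big)_r(r^2u_r^2-\sin^2u)\,dr .
\]
The bubble $Q_n$ alone contributes $(2+o(1))\ell\la_n^2$ to $\zeta$. On the support of $\phi$, the energy of $(g,u_t)$ and of each other bubble, weighted by $r^2$, is $o(\ell\la^2)$. So on $I$,
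\[
\zeta=(2+o(1))\ell\la_n^2,\qquad|\zeta'|\les_\eps\la\sqrt{p\ell}.
\]
Consequently the functions
\[
Y(s)=\frac{\zeta(t+R\sqrt\ell\,s)}{2\ell\la^2}=\frac{\la_n(t+R\sqrt\ell\,s)^2}{\la^2}+o(1)
\]
are uniformly Lipschitz, and $Y''=\zeta''/(2p)$. Pass to a subsequence along which the rescaled intervals converge to an interval $I_\infty$ and $Y$ converges locally uniformly to a function $Y_\infty$.

For $r\simeq R$ we have, modulo $\pi\mathbb Z$,
\[
\cQ=h+o(\sqrt p),\qquad h=2\iota_{n-1}r/\la_{n-1}-2\iota_n\la_n/r,
\]
and likewise for $r\p_r\cQ$. Since $\sigma_n=1$, we have $r^2h_r^2-h^2=-16p_n$. Also
\[
\Delta\phi\ge-C\eps,\qquad|(\phi_r/r)_r|\le C\eps/r,\qquad\int(\phi_r/r)_r\,dr=-2 .
\]
It follows that
\begin{equation}\label{convex}
\zeta''\ge16p_n-C\eps p-o(p)+\int\Big(\frac{\phi_r}r\Big)_r(r^2h_rg_r-hg)\,dr .
\end{equation}

The functions $\tilde g(s,r)=p^{-1/2}g(t+R\sqrt\ell\,s,Rr)$ are bounded in $L^\infty_sH$. For $r\simeq R$ the equation reads
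\[
u_{tt}=\Delta g-r^{-2}g+O(p^{3/2}R^{-2}).
\]
After rescaling, the left side becomes $\ell^{-1/2}\p_s$ of a bounded sequence in $L^\infty_sL^2$. So every weak-$*$ limit of $\tilde g$ solves $\Delta\tilde g=r^{-2}\tilde g$ on $r>0$. Such a limit vanishes, since no nonzero combination of $r$ and $1/r$ lies in $H$.

The rescaled $h$ converges locally uniformly, together with its $r$-derivative. Therefore the last term of \eqref{convex}, divided by $p$, tends to zero in distributions in $s$. As $p_n/p\ge\frac12-o(1)$, we get $Y_\infty''\ge3$ when $\eps$ is small.

Since $\frac14\le Y_\infty\le4$, the interval $I_\infty$ is bounded. Thus $|I|\les R\sqrt\ell$, and the endpoints of $I$ are the times $t_\pm$. Finally $Y_\infty(0)=1$, so by convexity $Y_\infty$ cannot equal $\frac14$ at both endpoints.
\end{proof}

Start from a large good time $t_0$. Let $t_1$ be a time given by Lemma~\ref{eject} at which $\la_n$ has doubled. The scales $\la_j$ with $j<n$ change only by factors $1+o(1)$ between $t_0$ and $t_1$. So $t_1$ is good, and $p_n(t_1)\ge\frac32p_n(t_0)$.

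Apply the lemma at $t_1$. In the direction of $t_0$, the first exit value is $\la_n(t_1)/2$. Hence $\la_n$ doubles again in the opposite direction. Continuing, we obtain a monotone sequence of good times $t_i$ with
\[
p_n(t_{i+1})\ge\tfrac32p_n(t_i),\qquad|t_{i+1}-t_i|\les\la_1(t_i)\,p_n(t_i)^{1/3}.
\]
As long as the $t_i$ lie in $[t_0/2,2t_0]$, we have $p_n(t_i)\le1$ and $\la_1(t_i)=o(t_0)$. The steps are then dominated by a geometric series with sum $o(t_0)$. So the sequence never leaves this interval, and $p_n(t_i)\to\infty$. This contradiction completes the proof of Theorem~\ref{T2}.\qed

\end{document}
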